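\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Jac}{\operatorname{Jac}}

\title[Geometry of H\'enon Cantor attractors]{The Cantor attractors of
strongly dissipative H\'enon maps of stationary type never have bounded
geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Carvalho, Lyubich and Martens asked whether the Cantor attractor of a
strongly dissipative, infinitely renormalizable H\'enon-like diffeomorphism
can have bounded geometry. Hazard, Lyubich and Martens excluded this for
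almost every value of the average Jacobian. We exclude it for every value,
for period doubling and for all other stationary combinatorics. We also prove
that the attractor has the same Hausdorff dimension as its one-dimensional
counterpart, and that the conjugacy between two such attractors is always
H\"older, with an explicit critical exponent.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{H\'enon-like map} is a real analytic map of a rectangle which has the
form
\[
F(x,y)=(f(x)-\varepsilon(x,y),\,x),
\]
where $f$ is unimodal with a non-degenerate critical point. The main example
is the quadratic H\'enon map $(x,y)\mapsto(x^2+c-by,x)$. Throughout, $F$ is an
orientation preserving diffeomorphism onto its image, and it is
\emph{strongly dissipative}: $\varepsilon$ is small on a fixed complex
neighbourhood of the rectangle.

Fix a unimodal permutation $\upsilon$ of length $p\geq2$. We write
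$\cI_\upsilon$ for the class of maps as above which are infinitely
renormalizable with stationary combinatorics $\upsilon$. This class was
introduced in \cite{CLM} for period doubling, $p=2$, and in \cite{H} in
general. Each $F\in\cI_\upsilon$ has a Cantor attractor $\cO_F$. It is
parameterized by a homeomorphism
\[
P:\Z_p\to\cO_F,\qquad F(P(w))=P(w+1),
\]
where $\Z_p=\varprojlim\Z/p^n\Z$ and $P(0)$ is a distinguished point called
the \emph{tip}. If $\mu$ is the invariant probability measure on $\cO_F$, the
\emph{average Jacobian} of $F$ is
\[
b_F:=\exp\int\log\Jac F\,d\mu\in(0,1).
\]

A \emph{piece of depth $n$} is the image under $P$ of a residue class modulo
$p^n$. It is the union of $p$ pieces of depth $n+1$, its \emph{children}. We
say that $\cO_F$ has \emph{bounded geometry} if there is $c>0$ such that the
distance between any two children of a piece is at least $c$ times the
diameter of that piece. The definitions in \cite{CLM,HLM} use boxes which
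enclose the pieces, and they imply this one.

For unimodal maps of stationary type, bounded geometry is a consequence of
Sullivan's real bounds \cite{S}. In two dimensions it usually fails:

\begin{thm}[\cite{HLM}]\label{thm:hlm}
Let $F_b\in\cI_\upsilon$ be a family parameterized by the average Jacobian.
For Lebesgue almost every small $b$, the geometry of $\cO_{F_b}$ is unbounded.
\end{thm}

For $p=2$, the same conclusion was obtained earlier in \cite{CLM} for a
topologically generic $b$. Both results leave an exceptional set of Jacobians.
The list of problems at the end of \cite{CLM} asks whether bounded geometry
can occur for any $b\neq0$. We show that it cannot.

\begin{mainthm}
For every $\upsilon$ and every $F\in\cI_\upsilon$, the geometry of $\cO_F$ is
unbounded.
\end{mainthm}

The same list asks whether the conjugacy between two attractors is always
H\"older, and, following a suggestion of Avila, whether the Hausdorff
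dimension of $\cO_F$ depends only on $b_F$. Our estimates answer these
questions too. Let $d_*$ be the Hausdorff dimension of the Cantor attractor of
the one-dimensional renormalization fixed point of type $\upsilon$.

\begin{thm}\label{thm:size}
Let $F,\tilde F\in\cI_\upsilon$.
\begin{enumerate}
\item The Hausdorff and box dimensions of $\cO_F$ are both equal to $d_*$.
\item The conjugacy $\cO_F\to\cO_{\tilde F}$ which matches the tips is
$\alpha$-H\"older for every $\alpha<\alpha_0$ and for no $\alpha>\alpha_0$,
where
\[
\alpha_0:=\min\left\{1,\ \frac12\left(1+\frac{\log b_{\tilde F}}{\log b_F}
\right)\right\}.
\]
\item There is $C>0$ such that the distance between any two children of a
piece of $\cO_F$ of depth $n\geq2$ is at least $n^{-C}$ times the diameter of
that piece.
\end{enumerate}
\end{thm}

Lyubich and Martens \cite{LM} proved that the dimension of the measure $\mu$
is universal. Part (1) is the corresponding statement for the attractor
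itself. In part (2), the upper bound on the exponent for $b_{\tilde F}>b_F$ is
the non-rigidity theorem of \cite{CLM,H}. What we add is that the conjugacy is
H\"older and that this bound is sharp.

Our strategy is the one by which Yampolsky and Yang \cite{YY} proved that
golden-mean Siegel disks of dissipative H\'enon maps do not have smooth
boundaries. They compare long compositions of renormalization coordinate
changes with one-dimensional compositions. A regularity property of the
invariant set then passes to the one-dimensional limit, where it contradicts
the presence of a critical point. In their case the critical point doubles
angles. In ours, bounded geometry would force the limit map to be affine in a
suitable analytic coordinate.

The geometry degenerates when a fold brings two neighbouring pieces together.
This mechanism is due to \cite{CLM}, and it also underlies \cite{HLM} and
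Yang's work on Siegel boundaries \cite{Y}. In \cite{CLM,HLM} the position of
the fold is governed by $b^{p^k}$, which must approach suitable values. We
follow the $k$-th renormalization for an arbitrary number $m$ of iterates,
and find a fold for each $m$. Its position involves $b^{mp^k}$ and the
derivative of the limit map along its critical orbit. The nonlinearity of the
limit map spreads these positions densely, whatever $b$ is. Nonlinearity plays
a similar part in the study of intersections of Cantor sets \cite{MY}.

\section{Review of renormalization theory for H\'enon-like maps}

This section collects the known results that we use. The letters $C,c>0$ and
$\theta\in(0,1)$ denote constants which may depend on the maps and may change
from line to line. We use the maximum norm on $\R^2$.

\subsection{One-dimensional renormalization: the fixed point}

The renormalization fixed point of type $\upsilon$ (see \cite{S,McM,L}) is an
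analytic unimodal map $g$ of $J:=[g(1),1]$, where $g(1)<0$. It satisfies
\[
g^p(\lambda x)=\lambda g(x),\qquad g(x)=1+ax^2+O(x^3),\qquad
0<|\lambda|<1,\quad a<0,
\]
and $0$ is its only critical point in $J$. The critical orbit is infinite. We
denote its points by
\[
x_m:=g^{m+1}(0),\qquad m\geq-1.
\]
The intervals $J_i:=g^{i+1}(\lambda J)$, $0\leq i<p$, are pairwise disjoint.
There are analytic diffeomorphisms $\omega_i:J\to J_i$ such that
\begin{equation}\label{eq:omega}
\omega_{p-1}(x)=\lambda x,\qquad
g\circ\omega_i=\omega_{i+1}\quad(i<p-1),\qquad
g(\lambda x)=\omega_0(g(x)).
\end{equation}
The last identity gives $\omega_0(1)=1$ and $\omega_0'(1)=\lambda^2$.

For an integer $w=w_0+w_1p+\dots+w_{n-1}p^{n-1}$ with digits $0\leq w_l<p$, set
\[
\omega^n_w:=\omega_{w_0}\circ\dots\circ\omega_{w_{n-1}}=g^w\circ\omega_0^n,
\qquad L^n_w:=|\omega^n_w(J)|.
\]
The lower index of $L^n_w$ is read modulo $p^n$. The intervals
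$\omega^n_w(J)$ form the $n$-th renormalization cycle of $g$, and they shrink
to its Cantor attractor $\cO_*$.

\begin{thm}[Real bounds; {\cite{S}, \cite[Chapter VI]{dMvS}}]\label{thm:real}
The maps $\omega^n_w$ have uniformly bounded distortion on $J$, and
$\sum_{w<p^n}L^n_w\leq C\theta^n$.
\end{thm}

Thus $\cO_*$ is the limit set of a contracting system of analytic maps with
disjoint images. Consequently, it carries a probability measure which gives
$\omega^n_w(J)$ a mass comparable to $(L^n_w)^{d_*}$ (see
\cite[Chapter 5]{Fa}). The map $g$ sends each interval of a cycle onto the
next one, and its critical point is quadratic. Hence
\begin{equation}\label{eq:quadratic}
c\,(L^n_{w-1})^2\leq L^n_w\leq C L^n_{w-1}.
\end{equation}

We need some room around $J$. The maps $\omega_i$ send the endpoints of $J$ to
interior points, except that $\omega_0(1)=1$ and $\omega_1(1)=g(1)$. So for
$M>|\omega_1'(1)|$ and small $\epsilon>0$, the interval
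$I:=[g(1)-M\epsilon,1+\epsilon]$ is mapped by the $\omega_i$ onto disjoint
subintervals of its interior. By Theorem~\ref{thm:real}, there is $n$ with
$\sum_w\max_J|(\omega^n_w)'|<1$, and this persists on $I$ for small
$\epsilon$. Iterating, we get
\begin{equation}\label{eq:sum1d}
\sum_{w<p^n}\max_I|(\omega^n_w)'|\leq C\theta^n\qquad(n\geq0).
\end{equation}
In particular, the distortion is uniformly bounded on $I$ as well.

Finally, let
\[
v(x):=\lim_{n\to\infty}\lambda^{-2n}(\omega_0^n)'(x)
\]
be the derivative of the Koenigs coordinate of $\omega_0$. The limit is
uniform on $I$, the function $v$ is positive and analytic, and
\begin{equation}\label{eq:v}
v(1)=1,\qquad v(\omega_0(x))\,\omega_0'(x)=\lambda^2v(x).
\end{equation}

\subsection{Renormalization in two dimensions}

We state the next theorem in the affine coordinate in which $g$ is normalized
as above.

\begin{thm}[\cite{CLM} for $p=2$, \cite{H} in general]\label{thm:2d}
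Let $F\in\cI_\upsilon$. Its renormalizations $F_0=F,F_1,F_2,\dots$ are
H\'enon-like maps with positive Jacobians. They are related by changes of
coordinates
\[
\psi_{k,0}(x,y)=(\varphi_k(x,y),\ell_k(y)),\qquad
F_k^p\circ\psi_{k,0}=\psi_{k,0}\circ F_{k+1},
\]
where $\ell_k$ is affine, and the first component of
$F_k^{p-1}\circ\psi_{k,0}(x,y)$ is $\ell_k(x)$. As $k\to\infty$,
\[
F_k(x,y)\to(g(x),x),\qquad \psi_{k,0}(x,y)\to(\omega_0(x),\lambda y)
\]
exponentially fast on a fixed complex neighbourhood of $J\times J$.
\end{thm}

The \emph{scope maps} are $\psi_{k,i}:=F_k^i\circ\psi_{k,0}$, $0\leq i<p$. For
$0\leq w<p^n$, denote
\[
\Psi^n_{k,w}:=\psi_{k,w_0}\circ\psi_{k+1,w_1}\circ\dots\circ
\psi_{k+n-1,w_{n-1}}=F_k^w\circ\Psi^n_{k,0}.
\]
The images of these maps shrink to the points of $\cO_{F_k}$. The resulting
parameterizations $P_k:\Z_p\to\cO_{F_k}$ satisfy
\begin{equation}\label{eq:address}
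P_k(w+p^nu)=\Psi^n_{k,w}(P_{k+n}(u)),\qquad u\in\Z_p.
\end{equation}
The average Jacobian of $F_k$ is $b_F^{p^k}$.

\begin{thm}[{\cite[Theorem 10.1]{CLM}, \cite{H}}]\label{thm:nonrigid}
If $F,\tilde F\in\cI_\upsilon$ and $b_{\tilde F}>b_F$, then any H\"older
exponent of the conjugacy $\cO_F\to\cO_{\tilde F}$ which matches the tips is
at most $\frac12(1+\log b_{\tilde F}/\log b_F)$.
\end{thm}

\section{Proof of Main Theorem}

\subsection{Preliminaries}

We make two reductions. First, the affine maps
\[
H_k(x):=\lim_{n\to\infty}\ell_k\circ\dots\circ\ell_{k+n-1}(\lambda^{-n}x)
\]
converge exponentially to the identity, and
$\ell_k(H_{k+1}(x))=H_k(\lambda x)$. Conjugating $F_k$ by $H_k\times H_k$
preserves the conclusions of Theorem~\ref{thm:2d}. So we may assume that
$\ell_k(x)=\lambda x$ for all $k$.

Second, by \eqref{eq:address}, $\cO_F$ is a disjoint union of $p^k$
bi-Lipschitz copies of $\cO_{F_k}$, and pieces correspond to pieces. Hence, in
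proving the Main Theorem and Theorem~\ref{thm:size}, we may replace $F$ and
$\tilde F$ by $F_k$ and $\tilde F_k$ for any fixed $k$. This does not change
$\alpha_0$. We call this \emph{discarding initial levels}. With the levels
renumbered from $0$, we write
\[
b:=b_F,\qquad\beta_k:=b^{p^k},\qquad B:=I\times I.
\]

For fixed $n$, as $k\to\infty$, we have in $C^2(B)$
\begin{equation}\label{eq:limit}
\Psi^n_{k,0}\to(\omega^n_0(x),\lambda^ny),\qquad
\Psi^n_{k,w}\to(\omega^n_w(x),\omega^n_{w-1}(x))\quad(0<w<p^n).
\end{equation}
After discarding initial levels, we can therefore assume the following for all
$k$. The sets $\psi_{k,i}(B)$, $0\leq i<p$, lie in $B$, and their projections
to either axis are at distance at least $c$ from each other. Moreover, by
\eqref{eq:sum1d}, there is a fixed $n$ with
$\sum_w\max_B\|D\Psi^n_{k,w}\|<1/2$. The chain rule then gives
\begin{equation}\label{eq:sum2d}
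\sum_{w<p^n}\max_B\|D\Psi^n_{k,w}\|\leq C\theta^n\qquad(k,n\geq0).
\end{equation}
It follows from \eqref{eq:address}, \eqref{eq:limit} and \eqref{eq:sum2d} that
for each integer $i\geq0$,
\begin{equation}\label{eq:points}
P_k(i)\to(x_i,x_{i-1})\qquad\text{as }k\to\infty.
\end{equation}
The interval $I$ can be taken arbitrarily close to $J$. So we can also assume
that all of the above holds for a second interval $\hat I$ whose interior
contains $I\cup g(I)$, and that $F_k(B)\subset\hat I\times\hat I$.

The next lemma is a form of the universality theorem of \cite{CLM,H}. We
recall the proof, since we need the formula for the limit.

\begin{lem}\label{lem:jac}
As $k\to\infty$, we have $\beta_k^{-1}\Jac F_k(x,y)\to v(x)/v(g(x))$ uniformly
on $B$.
\end{lem}

\begin{proof}
Let $\Psi:=\Psi^k_{0,0}$ and $z\in B$. Since
$\Psi\circ F_k=F^{p^k}\circ\Psi$,
\[
\Jac F_k(z)=\Jac F^{p^k}(\Psi(z))\,\frac{\Jac\Psi(z)}{\Jac\Psi(F_k(z))}.
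\]
For $w<p^k$, the set $\Psi^k_{0,w}(B)$ contains the point $F^w(\Psi(z))$ and
the piece $P_0(w+p^k\Z_p)$, which has measure $p^{-k}$. The function
$\log\Jac F$ is Lipschitz on $B$. Hence, by \eqref{eq:sum2d},
\[
\log\Jac F^{p^k}(\Psi(z))=p^k\log b+O(\theta^k).
\]

Now take $z=(x,y)$ and $z'=(x',y')$ in $\hat I\times\hat I$. Then
\[
\log\frac{\Jac\Psi(z)}{\Jac\Psi(z')}=\sum_{i=0}^{k-1}
\log\frac{\partial_x\varphi_{k-i-1}(\Psi^i_{k-i,0}(z))}
{\partial_x\varphi_{k-i-1}(\Psi^i_{k-i,0}(z'))}.
\]
The $i$-th term is $O(\theta^i)$. As $k\to\infty$, it tends uniformly to
$\log\big(\omega_0'(\omega_0^i(x))/\omega_0'(\omega_0^i(x'))\big)$. So the sum
tends uniformly to $\log(v(x)/v(x'))$. It remains to put $z'=F_k(z)$.
\end{proof}

\subsection{Asymptotics of the compositions of scope maps}

We begin with compositions of a fixed length $N$. The second component of
$F_k$ is $x$, so we can write
\[
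\Psi^N_{k,m}=(X_m,X_{m-1}),\qquad 0\leq m<p^N,
\]
where the functions $X_m$ depend on $k$ and $N$, and
\[
X_{-1}=\lambda^Ny,\qquad X_{p^N-1}=\lambda^Nx.
\]
For $m\geq0$, the dependence of $X_m$ on $y$ disappears in the limit
\eqref{eq:limit}. We compute its leading term.

\begin{lem}\label{lem:segment}
Fix $N$ and $0\leq m<p^N$. As $k\to\infty$, uniformly on $B$,
\[
\partial_xX_m\to(\omega^N_m)'(x),\qquad
\beta_k^{-m}\,\partial_yX_{m-1}\to
\frac{\lambda^{3N}v(x)}{(\omega^N_m)'(x)\,v(\omega^N_m(x))}.
\]
\end{lem}

\begin{proof}
The first limit is contained in \eqref{eq:limit}. We take Jacobians in
$\Psi^N_{k,m}=F_k^m\circ\Psi^N_{k,0}$. The $m$ factors given by
Lemma~\ref{lem:jac} telescope, and by \eqref{eq:v},
\[
\frac{\partial_xX_m\,\partial_yX_{m-1}-\partial_yX_m\,\partial_xX_{m-1}}
{\beta_k^{m}}\ \to\
\lambda^N(\omega_0^N)'(x)\frac{v(\omega_0^N(x))}{v(\omega^N_m(x))}
=\frac{\lambda^{3N}v(x)}{v(\omega^N_m(x))}.
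\]
This proves the second limit provided that $\partial_yX_m=O(\beta_k^{m+1})$.
That bound is trivial for $m=p^N-1$. For smaller $m$ it follows from the
second limit for $m+1$. The lemma follows by downward induction.
\end{proof}

Apply the lemma with $N=1$. After discarding further initial levels, we get
for all $k$ and $i$
\begin{equation}\label{eq:matrix}
\begin{gathered}
D\psi_{k,i}=\begin{bmatrix}a_{11}&a_{12}\\ a_{21}&a_{22}\end{bmatrix},\qquad
|a_{11}|\asymp1,\qquad |a_{22}|\asymp\beta_k^i,\\
a_{21}=O(1),\qquad a_{12}=O(\beta_k^{i+1}),\qquad
|a_{11}a_{22}-a_{12}a_{21}|\asymp\beta_k^i.
\end{gathered}
\end{equation}
The estimate for the determinant follows from the other four, as $\beta_k$ is
small. The diagonal entries do not change sign on $B$. Hence
\eqref{eq:matrix} also holds for the average of $D\psi_{k,i}$ over any segment
in $B$.

We now compare compositions of arbitrary length with one-dimensional ones. This
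is our counterpart of the estimates in \cite[\S3.2]{YY}.

\begin{lem}\label{lem:shadow}
Let $k,n\geq0$ and $0\leq w<p^n$. For $z=(x,y)$ and $z'=(x',y')$ in $B$, write
\[
(\Delta x,\Delta y):=\Psi^n_{k,w}(z')-\Psi^n_{k,w}(z).
\]
Then, with constants independent of $k,n,w,z,z'$,
\[
\Delta x=e^{O(\theta^k)}\big(\omega^n_w(x')-\omega^n_w(x)\big)+O(\beta_k).
\]
If $w=0$, then $\Delta y=\lambda^n(y'-y)$, and the term $O(\beta_k)$ can be
replaced by $O(\beta_k|\Delta y|)$.
\end{lem}

\begin{proof}
Set $z_n:=z$ and $s_n:=x$, and for $l<n$ let
\[
z_l:=\psi_{k+l,w_l}(z_{l+1}),\qquad s_l:=\omega_{w_l}(s_{l+1}).
\]
Define $z_l'$ and $s_l'$ in the same way. The first component of
$\psi_{k+l,w_l}$ is $O(\theta^{k+l})$-close to $\omega_{w_l}$ in $C^1$. By
\eqref{eq:sum1d}, all compositions of the $\omega_i$ are uniformly Lipschitz.
Summing the errors, we see that the first coordinate of $z_l$ is
$s_l+O(\theta^{k+l})$, and likewise for $z_l'$.

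Let $(\Delta x_l,\Delta y_l):=z_l'-z_l$. By \eqref{eq:matrix},
\[
\Delta x_l=A_l\,\Delta x_{l+1}+O(\beta_{k+l}|\Delta y_{l+1}|),
\]
where $A_l$ is the average of $a_{11}$ over $[z_{l+1},z'_{l+1}]$. Thus
\[
\Delta x=A_0\cdots A_{n-1}(x'-x)
+\sum_{l<n}O\big(|A_0\cdots A_{l-1}|\,\beta_{k+l}\,|\Delta y_{l+1}|\big).
\]
Up to a factor $e^{O(\theta^{k+l})}$, the number $A_l$ is the average of
$\omega'_{w_l}$ over $[s_{l+1},s'_{l+1}]$. The product of these averages,
multiplied by $x'-x$, is $s_0'-s_0$. This gives the main term. It also shows
that the partial products are bounded, so the sum is $O(\beta_k)$.

If $w=0$, then $|A_0\cdots A_{l-1}|\leq C\lambda^{2l}$ and
$\Delta y_{l+1}=\lambda^{-l-1}\Delta y$. So in this case the sum is
$O(\beta_k|\Delta y|)$.
\end{proof}

\subsection{The positions of the folds}

Define non-zero real numbers, which depend only on $g$, by
\[
D_m:=(g^m)'(1),\quad E_m:=v(x_m)D_m\quad(m\geq0),\qquad
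h_m:=-\frac{1}{aE_mD_{m-1}}\quad(m\geq1).
\]
Also put $y_i:=x_{i-1}$. The next proposition says that the fold created by
$m$ iterates of $F_k$ lies at height approximately $\beta_k^mh_m$ above the
tip.

\begin{prop}\label{prop:fold}
There is a constant $C_0$, depending only on $F$, with the following property.
Fix $m\geq1$ and $N$ with $m<p^N$. Suppose that along a sequence $k\to\infty$
there are integers $r=r(k)$ such that
\begin{equation}\label{eq:resonance}
\beta_k^m\,h_m\,\lambda^{-N-r}\to\xi\neq0.
\end{equation}
For integers $i\geq0$, set $q_i:=P_0\big(p^k(m+p^{N+r}i)\big)$. If $i,i'\geq1$
and $y_{i'}\neq\xi$, then along this sequence
\[
\limsup\frac{|q_i-q_0|}{|q_{i'}-q_0|}\leq
C_0\,\frac{|y_i(y_i-\xi)|}{|y_{i'}(y_{i'}-\xi)|}.
\]
\end{prop}

\begin{proof}
Condition \eqref{eq:resonance} gives $\beta_k^m\asymp|\lambda|^r$, so
$r\to+\infty$. By \eqref{eq:address},
\[
q_i=\Psi^k_{0,0}\circ\Psi^N_{k,m}\circ\Psi^r_{k+N,0}\big(P_{k+N+r}(i)\big).
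\]
We follow the points with indices $i$ and $0$ through these three maps, and
denote their successive differences by $(\Delta_1x,\Delta_1y)$,
$(\Delta_2x,\Delta_2y)$ and $q_i-q_0$. The symbols $O$ and $o$ in this proof
may depend on $m$, $N$, $\xi$ and $i$.

\emph{The first map.} By \eqref{eq:points}, the two initial points tend to
$(x_i,y_i)$ and $(1,0)$. By \eqref{eq:omega},
\[
\omega_0^r(x_i)-\omega_0^r(1)=g(\lambda^ry_i)-1=\lambda^{2r}(ay_i^2+o(1)).
\]
We also have $(\omega_0^r)'=O(\lambda^{2r})$ and
$\beta_{k+N}=\beta_k^{p^N}=o(\lambda^r)$. Hence Lemma~\ref{lem:shadow} with
$w=0$ gives
\[
\Delta_1x=\lambda^{2r}(ay_i^2+o(1)),\qquad \Delta_1y=\lambda^r(y_i+o(1)).
\]
One of the two image points is $P_{k+N}(0)$, so both tend to $(1,0)$.

\emph{The second map.} Since $\omega^N_m=g^m\circ\omega_0^N$, we have
$(\omega^N_m)'(1)=\lambda^{2N}D_m$. By Lemma~\ref{lem:segment}, on the segment
joining the two points,
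\[
\partial_xX_{m-1}=\lambda^{2N}D_{m-1}+o(1),\qquad
\partial_yX_{m-1}=\beta_k^m\big(\lambda^N/E_m+o(1)\big).
\]
We substitute $1/E_m=-aD_{m-1}h_m$ and use \eqref{eq:resonance} to obtain
\begin{equation}\label{eq:cancel}
\Delta_2y=\lambda^{2N+2r}\big(aD_{m-1}\,y_i(y_i-\xi)+o(1)\big).
\end{equation}
Since $\partial_xX_m=O(1)$ and $\partial_yX_m=O(\beta_k^{m+1})$, we also have
$\Delta_2x=O(\lambda^{2r})$.

\emph{The third map.} Lemma~\ref{lem:shadow}, applied to $\Psi^k_{0,0}$, gives
\[
|\lambda|^k|\Delta_2y|\ \leq\ |q_i-q_0|\ \leq\
C_0|\lambda|^k\big(|\Delta_2y|+|\lambda|^k|\Delta_2x|\big),
\]
where $C_0$ depends only on $F$. Here $|\lambda|^k|\Delta_2x|=o(\lambda^{2r})$.
We use the upper bound for $i$ and the lower bound for $i'$. The common factor
$\lambda^{2N+2r}aD_{m-1}$ in \eqref{eq:cancel} cancels, and the claim follows.
\end{proof}

Condition \eqref{eq:resonance} is a statement about the compact abelian group
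\[
G:=(\R\setminus\{0\})/\lambda^{\Z}.
\]
This group is a circle if $\lambda<0$, and has two circles as its components
if $\lambda>0$. We write $[s]$ for the class of $s$ in $G$. The set of limit
points of the sequence $[\beta_k]$ is non-empty, compact, and mapped into
itself by $t\mapsto t^p$. By Birkhoff's recurrence theorem, it contains a point
$t$ such that
\begin{equation}\label{eq:recurrent}
t^{p^l}\to t\quad\text{along some sequence }l\to\infty.
\end{equation}
We fix such a $t$. The critical point of $g$ is decisive in the next proof.

\begin{prop}\label{prop:dense}
The closure of $\{t^m[h_m]:m\geq1\}$ contains a connected component of $G$.
\end{prop}

\begin{proof}
Fix $m,n\geq0$ and let $l\to\infty$. We have $x_{p^ln}=\omega_0^l(x_n)\to1$.
Differentiating the identity $g^{p^ln}\circ\omega_0^l=\omega_0^l\circ g^n$ at
the point $1$, we get
\[
D_{p^ln}=\lambda^{-2l}(\omega_0^l)'(x_n)\,D_n\to E_n.
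\]
By the chain rule, $D_{m+p^ln}=(g^m)'(x_{p^ln})D_{p^ln}\to D_mE_n$. Also
$x_{m+p^ln}\to x_m$. Therefore
\begin{equation}\label{eq:mult}
E_{m+p^ln}\to E_mE_n,\qquad h_{1+p^ln}\to h_1E_n^{-2}.
\end{equation}

Let $\gamma_m:=t^m[E_m^{-2}]$, and let $\Gamma$ be the closure of
$\{\gamma_m:m\geq0\}$. Along the sequence in \eqref{eq:recurrent}, we obtain
from \eqref{eq:mult}
\[
\gamma_{m+p^ln}\to\gamma_m\gamma_n,\qquad
t^{1+p^ln}[h_{1+p^ln}]\to t[h_1]\gamma_n.
\]
By the first limit, $\Gamma$ is a closed subsemigroup of a compact group, and
hence a subgroup. By the second, the closure in the statement contains the
coset $t[h_1]\Gamma$. An infinite closed subgroup of $G$ contains the identity
component. So it suffices to show that $\Gamma$ is infinite.

Suppose that $\Gamma$ is finite. Consider the analytic function
\[
\Theta(x):=\frac{v(g(x))\,g'(x)}{v(x)},\qquad x\in I,
\]
which is the derivative of $g$ in the Koenigs coordinate. We have
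$E_{m+1}/E_m=\Theta(x_m)$, and so
\[
[\Theta(x_m)^2]=t\,\gamma_m\gamma_{m+1}^{-1}\in t\Gamma.
\]
Thus the numbers $\Theta(x_m)^2$ lie in finitely many cosets of
$\lambda^{\Z}$. The union of these cosets has no accumulation point in
$\R\setminus\{0\}$. The points $x_{p^l}$ are distinct and tend to $1$, and
$\Theta(1)\neq0$. It follows that $\Theta(x_{p^l})=\Theta(1)$ for all large
$l$. By analyticity, $\Theta$ is a non-zero constant. But $\Theta(0)=0$,
because $0$ is a critical point of $g$. This is a contradiction.
\end{proof}

\subsection{The geometry of the attractor is not bounded}

\begin{proof}[Proof of the Main Theorem]
Since $y_1=1>0$ and $y_2=g(1)<0$, we can choose $i\in\{1,2\}$ such that
$[y_i]$ lies in the component given by Proposition~\ref{prop:dense}. Set
$i':=i+p^2$. The critical orbit of $g$ is infinite, so $0$, $y_i$ and $y_{i'}$
are distinct.

Let $\delta>0$ be small. By Proposition~\ref{prop:dense}, there are $m\geq1$
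and $\xi\neq0$ such that
\[
t^m[h_m]=[\xi],\qquad|\xi-y_i|<\delta.
\]
Fix $N$ with $m<p^N$, and take a sequence $k\to\infty$ along which
$[\beta_k]\to t$. Then $[\beta_k^mh_m]\to[\xi]$, so \eqref{eq:resonance} holds
for suitable integers $r(k)$. By Proposition~\ref{prop:fold}, for large $k$ in
this sequence,
\[
|q_i-q_0|\leq C_1\delta\,|q_{i'}-q_0|,
\]
where $C_1$ depends only on $C_0$, $y_i$ and $y_{i'}$.

Let $Q$ be the smallest piece containing $q_0$ and $q_i$. These points lie in
different children of $Q$. Since $p^2$ does not divide $i$, the depth of $Q$
is at most $k+N+r+1$. The addresses of $q_i$ and $q_{i'}$ agree modulo
$p^{k+N+r+2}$, so $q_{i'}\in Q$. Hence two children of $Q$ are at distance at
most $C_1\delta$ times the diameter of $Q$. As $\delta$ is arbitrary, the
geometry of $\cO_F$ is unbounded.
\end{proof}

\section{Proof of Theorem~\ref{thm:size}}

\subsection{The size of a piece}

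We split a composition of $n$ scope maps into two parts. The levels beyond
roughly $\log_pn$ are so close to one-dimensional that
Lemma~\ref{lem:shadow} applies with a negligible error. The remaining levels
are few, and for them the following estimate suffices.

\begin{lem}\label{lem:weights}
Let $K\geq1$ and $0\leq j<p^K$. If $z,z'\in B$ and $z'-z=(\Delta x,\Delta y)$,
then
\[
C^{-K}\leq\frac{|\Psi^K_{0,j}(z')-\Psi^K_{0,j}(z)|}
{|\Delta x|+b^j|\Delta y|}\leq C^K.
\]
\end{lem}

\begin{proof}
The difference of the images equals $M_0\cdots M_{K-1}(z'-z)$, where $M_l$ is
the average of $D\psi_{l,i}$ over a segment in $B$, and $i$ is the $l$-th digit
of $j$. Let $j(l)\in[0,p^l)$ be the residue of $j$ modulo $p^l$, and put
$W_l:=\operatorname{diag}(1,b^{j(l)})$. Then $b^{j(l+1)}=b^{j(l)}\beta_l^i$. In
the notation of \eqref{eq:matrix},
\[
U_l:=W_lM_lW_{l+1}^{-1}=
\begin{bmatrix}
a_{11}&a_{12}\,\beta_l^{-i}\,b^{-j(l)}\\
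a_{21}\,b^{j(l)}&a_{22}\,\beta_l^{-i}
\end{bmatrix}.
\]
Since $\beta_l\leq b^{j(l)}\leq1$, the entries of $U_l$ are bounded, and
$|\det U_l|\asymp1$. So $\|U_l^{\pm1}\|\leq C$. The lemma now follows from
$M_0\cdots M_{K-1}=U_0\cdots U_{K-1}W_K$.
\end{proof}

Let $c_0:=\min_i\min_J|\omega_i'|\in(0,1)$, so that $L^n_w\geq c_0^n$. For
large $n$, choose $K=K(n)$ such that
\begin{equation}\label{eq:K}
\beta_K\leq c_0^{2n},\qquad p^K\leq Cn.
\end{equation}
When two maps are given, we choose one $K$ which serves for both. Write
$0\leq w<p^n$ as $w=j+p^Ku$ with $0\leq j<p^K$, and define
\[
S^n_w:=L^{n-K}_u+b^jL^{n-K}_{u-1}.
\]

\begin{prop}\label{prop:size}
For large $n$, the piece $P_0(w+p^n\Z_p)$ has diameter at most $n^CS^n_w$, and
any two of its children are at distance at least $n^{-C}S^n_w$.
\end{prop}

\begin{proof}
We have $\Psi^n_{0,w}=\Psi^K_{0,j}\circ\Psi^{n-K}_{K,u}$. Take $z,z'\in B$, and
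let $(\Delta x,\Delta y)$ be the difference of their images under
$\Psi^{n-K}_{K,u}$. If $u>0$, the second component of this map is the first
component of $\Psi^{n-K}_{K,u-1}$. If $u=0$, it is $\lambda^{n-K}y$, and
$L^{n-K}_{-1}=|\lambda|^{n-K}|J|$. By \eqref{eq:K}, $\beta_K$ is at most
$c_0^n$ times either of $L^{n-K}_u$ and $L^{n-K}_{u-1}$. So
Lemma~\ref{lem:shadow} and bounded distortion give
\[
|\Delta x|\leq CL^{n-K}_u,\qquad|\Delta y|\leq CL^{n-K}_{u-1}.
\]
If $z$ and $z'$ lie in two different sets $\psi_{n,i}(B)$, then both
coordinates of $z'-z$ are bounded away from $0$. In this case the same
argument gives
\[
|\Delta x|\geq cL^{n-K}_u,\qquad|\Delta y|\geq cL^{n-K}_{u-1}.
\]
Now apply Lemma~\ref{lem:weights}. By \eqref{eq:K}, the factor $C^K$ is
bounded by a power of $n$.
\end{proof}

\subsection{Dimension and H\"older exponents}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Part (3) follows from Proposition~\ref{prop:size}, after increasing $C$ to
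cover finitely many small depths.

For the other two parts, let $q,q'\in\cO_F$ lie in different children of the
piece $P_0(w+p^n\Z_p)$. It is enough to consider large $n$. By
Proposition~\ref{prop:size} and \eqref{eq:sum2d},
\begin{equation}\label{eq:pair}
S^n_w\leq n^C|q-q'|,\qquad n\leq C\log\frac1{|q-q'|}.
\end{equation}

(1) The points of $\cO_*$ with the same addresses as $q$ and $q'$ are at
distance at most
\[
L^n_w\leq CL^{n-K}_u\leq CS^n_w.
\]
By \eqref{eq:pair}, the bijection $\cO_F\to\cO_*$ which preserves addresses is
$\alpha$-H\"older for every $\alpha<1$. Hence the Hausdorff dimension of
$\cO_F$ is at least $d_*$.

It remains to bound the upper box dimension. Let $\delta>0$ be small, and
consider the maximal intervals $\omega^l_u(J)$ of length at most $\delta$.
They are disjoint, cover $\cO_*$, and have length at least $c\delta$. The
measure on $\cO_*$ described after Theorem~\ref{thm:real} shows that there are
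at most $C\delta^{-d_*}$ of them. The corresponding classes $u+p^l\Z_p$
partition $\Z_p$, and so do their translates $u+1+p^l\Z_p$.

Let $k$ be the least integer with $\beta_k\leq\delta$, so that
$p^k\leq C\log(1/\delta)$. We apply Lemma~\ref{lem:shadow} to both
coordinates, as in the proof of Proposition~\ref{prop:size}. Together with
\eqref{eq:quadratic}, it shows that $P_k(u+1+p^l\Z_p)$ has diameter at most
\[
C(L^l_{u+1}+L^l_u+\beta_k)\leq C\delta.
\]
The set $\cO_F$ is the union of the images of $\cO_{F_k}$ under $p^k$ maps,
which are uniformly Lipschitz by \eqref{eq:sum2d}. So $\cO_F$ is covered by at
most $C\delta^{-d_*}\log(1/\delta)$ sets of diameter at most $C\delta$. Its
upper box dimension is therefore at most $d_*$.

(2) We mark the objects associated with $\tilde F$ by a tilde. Put
$X:=L^{n-K}_u$ and $Y:=L^{n-K}_{u-1}$, so that
\[
S:=S^n_w=X+b^jY,\qquad\tilde S:=\tilde S^n_w=X+\tilde b^jY.
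\]
If $\tilde b\leq b$, then $\tilde S\leq S$. If $\tilde b>b$, let
$\tau:=\log\tilde b/\log b\in(0,1)$. By \eqref{eq:quadratic}, we have
$Y\leq CX^{1/2}\leq CS^{1/2}$. Hence
\[
\tilde b^jY=(b^jY)^\tau\,Y^{1-\tau}\leq CS^{(1+\tau)/2}.
\]
In both cases $\tilde S\leq CS^{\alpha_0}$. Let $\tilde q,\tilde q'$ be the
images of $q,q'$ under the conjugacy. By Proposition~\ref{prop:size} for
$\tilde F$, and by \eqref{eq:pair},
\[
|\tilde q-\tilde q'|\leq n^C\tilde S\leq
C|q-q'|^{\alpha_0}\Big(\log\frac1{|q-q'|}\Big)^{C}.
\]
Thus the conjugacy is $\alpha$-H\"older for every $\alpha<\alpha_0$.

If $\alpha_0<1$, larger exponents are excluded by
Theorem~\ref{thm:nonrigid}. If $\alpha_0=1$, they are excluded by part (1),
since an $\alpha$-H\"older map with $\alpha>1$ would lower the positive
dimension $d_*$.
\end{proof}

\end{document}
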